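\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Tr}{\mathcal{T}}

\begin{document}

\title[Long-lived quasinormal modes for Kerr--AdS black holes]{Asymptotics of long-lived quasinormal modes for Kerr--AdS black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quasinormal frequencies of the Klein--Gordon equation on a subextremal Kerr--AdS spacetime are described asymptotically in every half-plane $\{\Im\lambda\geq-\gamma\}$, with no restriction on the rotation speed or the azimuthal number. The long-lived frequencies obey a Bohr--Sommerfeld condition, and their imaginary parts are computed to leading order. This yields a two-term Weyl law. It also shows that every black hole violating the Hawking--Reall bound has infinitely many growing modes, for every Klein--Gordon mass above the Breitenlohner--Freedman bound.
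\end{abstract}

\maketitle

\section{Introduction}

Outside a Kerr--AdS black hole there is an open set of light rays which reflect off the conformal boundary infinitely often and never reach the horizon. A wave carried by these rays interacts with the black hole only by tunneling. One therefore expects quasinormal modes (QNMs) whose quasinormal frequencies (QNFs) are exponentially close to the real axis. Formal WKB descriptions of such modes were given by Festuccia--Liu \cite{FL} for Schwarzschild--AdS, and by Dias--Horowitz--Marolf--Santos \cite{DHMS}, who also treated some rotating backgrounds.

Their existence was proved by Gannot. For Schwarzschild--AdS he obtained expansions of the real parts of the low overtones \cite{G14}. For Kerr--AdS, the main theorem of \cite{G17} converts the quasimodes of Holzegel--Smulevici \cite{HS} into a sequence of axisymmetric QNMs whose frequencies satisfy
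\begin{equation}\label{eq:old}
\ell/C<\Re\lambda_\ell<C\ell,\qquad 0<-\Im\lambda_\ell<e^{-\ell/D}
\end{equation}
for some $C,D>0$. This leaves open the location of the frequencies, their true decay rate, and their number; see \cite{Ke} for a heuristic discussion of the expected distribution.

The argument of \cite{G17} also requires the azimuthal number to stay bounded, which excludes superradiance. In units where $\Lambda=-3$, solutions with Dirichlet conditions are bounded under the Hawking--Reall bound $|a|<r_+^2$ \cite{HW}. When $|a|>r_+^2$, Dold \cite{Do} constructed growing modes for suitable Klein--Gordon masses, and for a prescribed mass when $|a|$ is close enough to $r_+^2$. He left open the case of an arbitrary black hole and an arbitrary mass. Related results for gravitational perturbations are in \cite{GHIW,Gr}.

These questions are answered here. Fix $\Lambda=-3$, $M>0$ and $|a|<1$ such that $\Delta_r=(r^2+a^2)(1+r^2)-2Mr$ has a simple largest root $r_+>0$. Set
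\[
\Xi=1-a^2,\qquad \Omega=\frac{a}{r_+^2+a^2},\qquad \varkappa=\frac{\Delta_r'(r_+)}{2\Xi(r_+^2+a^2)},\qquad x=\int_r^\infty\frac{\Xi(r^2+a^2)}{\Delta_r}\,dr .
\]
Thus $x=0$ at the conformal boundary and $x=\infty$ at the horizon. The equation is $(\Box_g+\nu^2-9/4)v=0$ with $\nu>0$ and Dirichlet conditions. A null geodesic has conserved quantities $p=(\lambda,m,K)$, and its radial and polar motions are governed by
\begin{gather*}
q(x)=\Big(\lambda-\frac{am}{r^2+a^2}\Big)^2-\frac{K\Delta_r}{(r^2+a^2)^2},\\
F(z)=\big(m-a\lambda(1-z^2)\big)^2-Kw(z),\qquad w(z)=(1-z^2)(1-a^2z^2),
\end{gather*}
where $z=\cos\theta$. Let $\Tr$ be the set of real $p$ such that $\lambda>0$, $(m-a\lambda)^2\leq K\leq\lambda^2$, and $q\leq0$ somewhere on $[0,\infty]$. For $p\in\Tr$ the set $\{q\leq 0\}$ is an interval $[x_1,x_2]$, the barrier. The angular, radial and tunneling actions are
\[
L=|m|+\frac{\Xi}{\pi}\int_{-1}^1\frac{(-F)_+^{1/2}}{w}\,dz,\qquad I=\int_0^{x_1}q^{1/2}\,dx,\qquad S=\int_{x_1}^{x_2}(-q)^{1/2}\,dx.
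\]

For fixed $m$ and $L$, the points of $\Tr$ form an arc parametrized by $\lambda\in[\lambda_-,\lambda_+]$; see Lemma \ref{lem:arc}. A dot denotes $d/d\lambda$ along this arc. At $\lambda_-=(L-am)/\Xi$ the ray glides along the conformal boundary. At $\lambda_+$ the barrier collapses to a photon orbit, with Lyapunov exponent $\mu=(2q'')^{1/2}/\dot q$ evaluated at $x_1=x_2$. The radial period is $T=2\dot I>0$. Given integers $\ell\geq|m|$ and $n\geq0$, let $\lambda^\sharp_{m\ell n}$ be the solution, when there is one, of
\begin{equation}\label{eq:BS}
L=\ell+\frac12,\qquad I=\pi\Big(n+\frac{\nu+1}{2}\Big).
\end{equation}

\begin{theo}[Main Theorem]\label{theo:main}
For each $\gamma>0$ there are $S_*,C>0$ with the following properties. Below, $S$ and $T$ are evaluated at the solution of \eqref{eq:BS}.
\begin{enumerate}\itemsep6pt
\item Each triple $(m,\ell,n)$ with $S\geq S_*$ gives a QNM with azimuthal number $m$ and frequency
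\[
\lambda_{m\ell n}=\lambda^\sharp_{m\ell n}+\mathcal O(\ell^{-1/7}+S^{-1}).
\]
These QNMs are linearly independent.

\item Let $k=\Re\lambda_{m\ell n}-m\Omega$. As $S\to\infty$, uniformly in $(m,\ell,n)$,
\begin{equation}\label{eq:width}
\Im\lambda_{m\ell n}=-(1+o(1))\,\sgn(k)\big(1-e^{-2\pi|k|/\varkappa}\big)\frac{G_n}{2T}\,e^{-2S},
\end{equation}
where
\[
G_n=\frac{2\pi}{n!\,\Gamma(n+\nu+1)}\Big(\frac{2n+\nu+1}{2e}\Big)^{2n+\nu+1}.
\]

\item With finitely many exceptions, every other QNF with $\Re\lambda\geq0$ and $\Im\lambda\geq-\gamma$ is attached to a photon orbit. That is, for some $\ell\geq|m|$ and $\lambda_+=\lambda_+(m,\ell+\frac12)$, one has $-C\leq\Re\lambda-\lambda_+\leq C\log\ell$ and
\[
\frac1{C\log\ell}\leq-\Im\lambda=\frac{\pi(\Re\lambda-\lambda_+)}{\log\ell}+\mathcal O\Big(\frac{\log\log\ell}{\log\ell}\Big).
\]
\end{enumerate}
\end{theo}

The QNFs are symmetric under $\lambda\mapsto-\bar\lambda$, so nothing is lost by taking $\Re\lambda\geq0$. The multiplicity of a QNF will mean the dimension of its space of QNMs. In the next two theorems, $I(\lambda)$ is the radial action at fixed $(m,L)$, extended by zero to $\lambda\leq\lambda_-$. The integrals are over real $(m,L)$ with $|m|\leq L$.

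\begin{theo}\label{theo:weyl}
For each $\gamma>0$, the number of QNFs with $0<\Re\lambda\leq R$ and $\Im\lambda\geq-\gamma$, counted with multiplicity, is
\[
c_0R^3+c_1\gamma R^2(\log R)^2+\mathcal O(R^2\log R\,\log\log R),
\]
where
\[
c_0=\frac1\pi\iint I(\min(1,\lambda_+))\,dm\,dL>0,\qquad c_1=\frac1{2\pi^2}\iint_{\lambda_+\leq1}\frac{dm\,dL}{\mu}>0.
\]
\end{theo}

\begin{theo}\label{theo:unstable}
The number of QNFs with $0<\Re\lambda\leq R$ and $\Im\lambda>0$, counted with multiplicity, is
\[
c_+R^3+\mathcal O(R^2),\qquad c_+=\frac1\pi\iint I(\min(1,m\Omega))\,dm\,dL.
\]
If $|a|>r_+^2$, then $c_+>0$, so there are infinitely many exponentially growing modes for every $\nu>0$. If $|a|\leq r_+^2$, there are at most finitely many.
\end{theo}

\begin{rem}
(1) Theorem \ref{theo:main} gives the optimal form of \eqref{eq:old}. Let
\[
s_*=\int_{r_+}^\infty\big(\Xi(r^2+a^2)-2Mr\big)_+^{1/2}\,\frac{dr}{\Delta_r}.
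\]
When $m=0$, the inequality $K\leq\lambda^2$ implies $S\leq\Xi s_*\lambda$, with equality at $\lambda_-$. Together with Lemma \ref{lem:actions}, this gives
\[
\Re\lambda_{0\ell0}=\ell/\Xi+\mathcal O(1),\qquad-\Im\lambda_{0\ell0}=e^{-2s_*\ell+\mathcal O(\log\ell)}.
\]
Moreover, every axisymmetric QNF with large real part has $-\Im\lambda\geq e^{-2\Xi s_*\Re\lambda}/(C\log\Re\lambda)$.

(2) In action-angle variables, $(2\pi)^3c_0$ is the phase space volume of the stably trapped rays with $\lambda\leq1$. The remark at the end of \cite[Section 3.6]{G17} bounds the number of QNFs in such a strip with $\Re\lambda\asymp R$ by $\mathcal O(R^{10})$.

(3) For $0<\nu<1$ and Neumann conditions, all three theorems hold with $\nu$ replaced by $-\nu$. The boundary condition then selects the other Frobenius solution at $x=0$, and the proofs use only $\nu>-1$.
\end{rem}

For $a=0$ the quantization rule \eqref{eq:BS} goes back to the formal analysis in \cite{FL}. Formula \eqref{eq:width} is a version of Gamow's formula for shape resonances \cite{HeSj,Se}, and $G_n$ is the analogue of Furry's correction \cite{Fu}. Widths of order $1/\log\ell$ near a barrier top with a homoclinic orbit are known in Euclidean scattering \cite{FR,BFRZ}. For other signs of $\Lambda$, Dyatlov \cite{Dy} described all QNFs of slowly rotating Kerr--de Sitter in strips, and Stucker \cite{St} proved a Weyl law for Schwarzschild. Those spacetimes have no stable trapping.

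Unlike \cite{G17}, this paper relies on the complete separability of the equation, so it says nothing about perturbations of the metric. It also does not settle the conjecture of \cite{JM} on the number of QNFs in large disks, for which Theorem \ref{theo:weyl} gives only a lower bound of the expected order.

\section{Proof of Theorems \ref{theo:main}--\ref{theo:unstable}}

The theorems are deduced from Propositions \ref{prop:confine}, \ref{prop:angular} and \ref{prop:radial} below. The last two are proved in Section \ref{sect:wkb}, and the first in Section \ref{sect:away}.

\subsection{Kerr--AdS metric and quasinormal modes}

With $\varrho^2=r^2+a^2\cos^2\theta$ and $\Delta_\theta=1-a^2\cos^2\theta$, the metric is
\[
g=\frac{\Delta_r}{\varrho^2\Xi^2}(dt-a\sin^2\theta\,d\phi)^2-\frac{\Delta_\theta\sin^2\theta}{\varrho^2\Xi^2}\big(a\,dt-(r^2+a^2)d\phi\big)^2-\varrho^2\Big(\frac{dr^2}{\Delta_r}+\frac{d\theta^2}{\Delta_\theta}\Big).
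\]
Near the horizon, the Kerr-star coordinates $t^\star,\phi^\star$ differ from $t-x$ and $\phi-\Omega x$ by smooth functions of $r$. As in \cite{G17,G18}, a QNM is a nonzero solution $e^{-i\lambda t^\star}u$ such that $u$ is stationary, is smooth up to $r=r_+$, has finite twisted energy, and satisfies $r^{3/2-\nu}u\to0$ as $r\to\infty$. The following facts are taken from \cite[Theorems 1, 2]{G18}. The QNFs form a discrete subset of $\mathbb C$. Each has finite multiplicity. Angular derivatives of QNMs, of any order, again have finite twisted energy.

The function $e^{-i\lambda t+im\phi}(r^2+a^2)^{-1/2}u(x)\psi(z)$ solves the equation when
\begin{gather}
\mathcal A(\lambda,m)\psi:=-(w\psi')'+\big(\Xi^2Z+(\nu^2-\tfrac94)a^2z^2\big)\psi=\Xi^2K\psi,\label{eq:angular}\\
u''+(q-V)u=0.\label{eq:radial}
\end{gather}
Here $Z=(m-a\lambda(1-z^2))^2/w$, and
\[
V=\frac{\partial_x^2(r^2+a^2)^{1/2}}{(r^2+a^2)^{1/2}}+\frac{(\nu^2-9/4)r^2\Delta_r}{\Xi^2(r^2+a^2)^2}.
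\]
Define
\[
A=\lambda^2-K,\quad B=(1+a^2)K+2a\lambda(m-a\lambda),\quad Q=K-(m-a\lambda)^2,\quad k=\lambda-m\Omega.
\]
Expanding gives
\begin{equation}\label{eq:quartics}
F=a^2Az^4+Bz^2-Q,\qquad \mathcal R(r):=(r^2+a^2)^2q=Ar^4-Br^2+2MKr-a^2Q.
\end{equation}
Let $|p|=|\lambda|+|m|+|K|^{1/2}$. Since $1/r=x/\Xi+\mathcal O(x^3)$, for complex $x$ near zero one has
\begin{equation}\label{eq:nearzero}
q=A-\beta x^2+\mathcal O(|p|^2x^3),\quad\beta=\frac{B+2a^2A}{\Xi^2},\qquad V=\frac{\nu^2-1/4}{x^2}+\mathcal O(1).
\end{equation}
For large $\Re x$, both $q$ and $V$ are holomorphic functions of $\sigma=e^{-2\varkappa x}$, and $q-V=k^2-\sum_{j\geq1}b_j\sigma^j$.

The boundary condition selects the Frobenius solution $\varphi=x^{1/2+\nu}(1+\mathcal O(x^2))$ of \eqref{eq:radial}. Regularity at the horizon selects
\begin{equation}\label{eq:frob}
f=e^{ikx}\sum_{j\geq0}f_j\sigma^j,\qquad f_0=1,\qquad4\varkappa^2j\,(j-ik/\varkappa)f_j=\sum_{l=1}^jb_lf_{j-l}.
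\end{equation}
Near the exceptional values $ik/\varkappa=1,2,\dots$, replace $f$ by $f/\Gamma(1-ik/\varkappa)$, which is entire in $k$. At an exceptional value this function is a nonzero multiple of the obstruction to solving the recursion, times the solution with the higher exponent. So it spans the regular solutions whenever it is not identically zero. Lemma \ref{lem:horizon} shows that this is the case at high frequency.

Write $[u,v]=uv'-u'v$ and $D(p)=[\varphi,f]$. Call $p$ a \emph{mode} if $m\in\mathbb Z$, $\Xi^2K$ is an eigenvalue of $\mathcal A(\lambda,m)$, and $\varphi$ is regular at the horizon. The QNMs with given $\lambda$ and $m$ form a finite dimensional space on which $\mathcal A(\lambda,m)$ acts. Each eigenvalue of this action gives a mode, because the eigenspaces of \eqref{eq:angular} are one dimensional. If these eigenvalues are algebraically simple for \eqref{eq:angular}, then the multiplicity of $\lambda$ is the number of modes $(\lambda,m,K)$.

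\subsection{The trapped set}

Call a real $p$ \emph{admissible} if $K\geq\inf_{|z|<1}Z$. This is a closed condition.

\begin{lem}\label{lem:cases}
An admissible $p\neq0$ is of one of the following types.
\begin{enumerate}\itemsep4pt
\item $A<0$, and $q<0$ exactly on an interval $[0,x_2)$. Here $x_2=\infty$ if $k=0$. Otherwise $x_2$ is a simple zero and $q>0$ on $(x_2,\infty]$.
\item $q>0$ on $[0,\infty]$.
\item $A,Q\geq0$ and $B,K>0$, and $\{q\leq0\}=[x_1,x_2]$, with $q<0$ in the interior. One has $x_1=0$ exactly when $A=0$, and $x_2=\infty$ exactly when $k=0$. Endpoints in $(0,\infty)$ are simple zeros unless $x_1=x_2$, in which case $0<x_1<\infty$ and $q''(x_1)>0$.
\end{enumerate}
The set $\Tr$ consists of the points of type (3) with $\lambda>0$, and is closed in $\mathbb R^3\setminus0$.
\end{lem}

\begin{proof}
If $K=0$, then $m=a\lambda(1-z^2)$ for some $z\in[-1,1]$. Hence $\mathcal R=\lambda^2(r^2+a^2z^2)^2$ with $\lambda\neq0$, which is type (2).

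Let $K>0$. Then $\mathcal R'(0)>0$ and $\mathcal R(r_+)=(r_+^2+a^2)^2k^2$. If $k=0$, then $\mathcal R'(r_+)=-K\Delta_r'(r_+)<0$.

If $A<0$, then $\mathcal R'$ is concave on $r>0$. So $\mathcal R$ increases and then decreases to $-\infty$, which gives type (1).

If $A\geq0$ and $B\leq0$, then $\mathcal R'>0$, so $k\neq0$ and $\mathcal R>0$ on $[r_+,\infty)$. Also $A>0$. Indeed, $A=0$ would give $F\geq F(1)=m^2$ on $[-1,1]$, hence $m=0$ by admissibility, and then $B=\Xi\lambda^2>0$. This is type (2).

If $A\geq0$ and $B>0$, then $F$ increases with $z^2$, so admissibility means $Q\geq0$. Now $\mathcal R'$ is convex. Either $\mathcal R$ is increasing, or it has a nondegenerate maximum, followed when $A>0$ by a nondegenerate minimum. This gives type (2) or (3).

Finally, $\Tr$ is the set of nonzero admissible points satisfying the closed conditions $\lambda\geq0$, $A\geq0$, $\min q\leq0$.
\end{proof}

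Points of $\Tr$ with $A=0$ are called \emph{glancing}. Those with $x_1=x_2$ form the \emph{top}.

\begin{lem}\label{lem:arc}
The function $L$ is holomorphic near $\Tr$, and $L>0$, $\partial_KL>0$ on $\Tr$. If $L\geq|m|$ and $L>0$, the points of $\Tr$ with these values of $m,L$ form an arc $K=K^\sharp(\lambda)$, $\lambda_-\leq\lambda\leq\lambda_+$. It is glancing only at $\lambda_-=(L-am)/\Xi$, and meets the top only at $\lambda_+$. Along the arc, $\dot q>0$ on $[0,x_1]$. At $\lambda_+$ one has $k>0$, and $\dot q>0$ on all of $[0,\infty]$.
\end{lem}

\begin{proof}
On $\Tr$, the real zeros of $F$ are $\pm z_0\in[-1,1]$, and any other zeros are imaginary and nonzero. Choose $F^{1/2}>0$ for $z>1$. The residues of $-\Xi F^{1/2}/w$ at $\pm1$ equal $|m|/2$, so
\begin{equation}\label{eq:contour}
L=-\frac1{2\pi i}\oint\frac{\Xi F^{1/2}}{w}\,dz
\end{equation}
over a thin contour around $[-1,1]$. This proves holomorphy. If $L=0$, then $m=Q=0$ and $B=-a^2\Xi\lambda^2$, which is impossible. By homogeneity, $L\asymp|p|$ on $\Tr$.

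Differentiation gives $\partial_KL=\frac{\Xi}{2\pi}\int_{-z_0}^{z_0}(-F)^{-1/2}dz>0$, understood as a limit when $z_0=0$. It also shows that $\dot K$ is the average of $\partial_\lambda Z$ with respect to $(-F)^{-1/2}dz$. On $[-z_0,z_0]$ one has $Z\leq K$, and hence
\[
|\partial_\lambda Z|=2|a|\Big(\frac{(1-z^2)Z}{1-a^2z^2}\Big)^{1/2}\leq2|a|K^{1/2}.
\]
Put $J=\Delta_r/(r^2+a^2)^2$, so that $a^2J<1$. The function $\lambda-am/(r^2+a^2)$ equals $\lambda>0$ at $x=0$, and cannot vanish at a finite $x$ where $q\geq0$. On $[0,x_1]$ it is therefore at least $(KJ)^{1/2}$, and
\[
\dot q=2\Big(\lambda-\frac{am}{r^2+a^2}\Big)-\dot KJ\geq2(KJ)^{1/2}\big(1-|a|J^{1/2}\big)>0.
\]
At the top this applies to every finite $x$. There $k\neq0$, hence $k>0$, and $\dot q(\infty)=2k>0$.

Near $\Tr$ the inequality $Q\geq0$ is equivalent to $L\geq|m|$, so it persists along a level curve of $(m,L)$. Since $\dot q>0$, such a curve can enter $\Tr$ only at a glancing point and leave it only at the top. It must do both, because $L\asymp|p|$.

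When $A=0$, pushing the contour in \eqref{eq:contour} to infinity gives $L=|\Xi\lambda+am|$. Here $\Xi\lambda+am=\lambda+a(m-a\lambda)>0$. So the initial point is $\lambda=\lambda_-$, $K=\lambda_-^2$. Conversely, this point lies in $\Tr$, since $Q=(L^2-m^2)/\Xi\geq0$ there.
\end{proof}

Put $h=1/|p|$ and $\hat p=(h\lambda,hm,h^2K)$. A sequence of points $p$ with $h\to0$ is \emph{almost real} if $\Im\lambda$ and $h\Im K$ are bounded. After passing to a subsequence, $\hat p$ converges to a real point $p_0$. Quantities evaluated at $p_0$ carry the subscript $0$. All estimates are proved along such sequences, and further subsequences are extracted freely. The resulting statements about QNFs are uniform, since any sequence of counterexamples would have a subsequence of this kind.

Near a glancing point, set
\begin{gather*}
E=\frac{A}{4\beta^{1/2}},\qquad E_\nu=\frac{\nu+1}2,\qquad c_\nu=\frac{\min(E_\nu,1)}4,\\
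G(E)=\frac{2\pi(E/e)^{2E}}{\Gamma(E+E_\nu)\Gamma(E+1-E_\nu)}.
\end{gather*}
Then $G(n+E_\nu)=G_n$. On $\Re E\geq E_\nu-2c_\nu$ the function $G$ does not vanish, and $G\to1$ as $\Re E\to\infty$ with $\Im E$ bounded. If $p_0$ is not glancing, set $G=1$.

Near the top, let $x_c$ be the critical point of $q$ and let $\alpha=q(x_c)$. The action $S$ is a contour integral around two turning points, so it extends holomorphically across the top. The action $I$ is continued to $\Re\alpha>0$ through $\Im\alpha>0$. Its endpoint $x_1$ then becomes the turning point above $x_c$.

\begin{lem}\label{lem:actions}
In the coordinates $(\lambda,m,L)$, the actions have the following properties.
\begin{enumerate}\itemsep4pt
\item Away from the top, $I$ is $C^1$ on $\Tr$ and $\dot I>0$. Near a glancing point, $I=\pi E(1+\mathcal O(x_1))$, and $I$ is holomorphic for $\Re A>0$, with gradient continuous up to $A=0$.
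\item On $\Tr$, $S\asymp\lambda_+-\lambda$ and $\nabla S=\mathcal O(1+|\log x_1|)$.
\item Near the top, $\alpha\asymp h^{-1}(\lambda-\lambda_+)$ and
\[
\dot I=\frac1{2\mu}\log\frac1{h|\lambda-\lambda_+|}+\mathcal O(1).
\]
The other first derivatives of $I$ are bounded by a multiple of this logarithm. For real $\lambda>\lambda_+$,
\[
\Im I=\frac{\pi(\lambda-\lambda_+)}{2\mu}\Big(1+\mathcal O\big((h(\lambda-\lambda_+))^{1/2}\big)\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For any derivative $\partial$ in the parameters, $\partial I=\frac12\int_0^{x_1}q^{-1/2}\partial q\,dx$, and similarly for $S$. Part (1) follows from Lemma \ref{lem:arc}, \eqref{eq:nearzero} and the substitution $x=x_1y$.

The logarithm in (2) comes from $\int_{x_1}^1(x^2-x_1^2)^{-1/2}dx$. Near $k=0$, the integrand for $\partial S$ is $\mathcal O((|k|+\sigma/h)(-q)^{-1/2})$, with $-q\asymp h^{-2}(\sigma-e^{-2\varkappa x_2})$. Its integral is bounded.

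Near the top, the holomorphic Morse lemma gives $q=\alpha+y^2$, with $dy/dx=(q''/2)^{1/2}$ at $x_c$. Freeze the smooth factors in the integrals at $y=0$, and use
\[
\int_{-c/h}^{-(-\alpha)^{1/2}}\frac{dy}{(\alpha+y^2)^{1/2}}=\frac12\log\frac1{h^2|\alpha|}+\mathcal O(1),\qquad\int_0^{\alpha^{1/2}}(\alpha-y^2)^{1/2}dy=\frac{\pi\alpha}4.
\]
This gives (3), and also $S\sim\pi(\lambda_+-\lambda)/\mu$ at the top. Since $S>0$ elsewhere on $\Tr$, (2) follows.
\end{proof}

\subsection{The three propositions}

\begin{prop}\label{prop:confine}
The imaginary parts of QNFs are bounded above. A sequence of modes with $\Re\lambda\geq0$, $\Im\lambda\geq-\gamma$ and $h\to0$ is almost real, and every limit point $p_0$ lies in $\Tr$.
\end{prop}

\begin{prop}\label{prop:angular}
Let $p$ be almost real, with $m\in\mathbb Z$ and $p_0\in\Tr$. For small $h$, $\Xi^2K$ is an eigenvalue of $\mathcal A(\lambda,m)$ if and only if $K=K_{m\ell}(\lambda)$ for an integer $\ell\geq|m|$. Here $K_{m\ell}$ is holomorphic, is real for real $\lambda$, and satisfies
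\[
K_{m\ell}(\lambda)=K^\sharp(\lambda)+\mathcal O(1),
\]
with $K^\sharp$ taken at $L=\ell+\frac12$. These eigenvalues are algebraically simple.
\end{prop}

\begin{prop}\label{prop:radial}
Let $p$ be almost real with $p_0\in\Tr$, and let $h$ be small. If $p_0$ is glancing and $\Re E\leq E_\nu-c_\nu$, then $D(p)\neq0$.

Suppose instead that $p_0$ is not glancing, or that $\Re E\geq E_\nu-2c_\nu$. Then there is a function $\rho$, holomorphic in $(\lambda,K)$, such that $D=0$ if and only if $\rho=1$. It has the following properties.
\begin{enumerate}\itemsep4pt
\item If $p_0$ is not at the top, then
\begin{equation}\label{eq:rho}
\rho=e^{2\pi iE_\nu-2iI}\big(1+\mathcal O(h^{1/7})\big).
\end{equation}
At the top this holds when $h|\alpha|$ is large, with an additional relative error $\mathcal O(1/(h|\alpha|))$.
\item For real $p$,
\begin{equation}\label{eq:modulus}
|\rho|^2=1+(1+o(1))\sgn(k)\big(1-e^{-2\pi|k|/\varkappa}\big)Ge^{-2S}.
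\end{equation}
\item If $p_0$ is at the top and $h\alpha$ is bounded, then for $x'=\Re x_c-C'h^{1/2}$ with $C'$ large,
\[
|\rho|\leq C\exp\Big(2\Im\int_0^{x'}q^{1/2}dx\Big).
\]
\end{enumerate}
\end{prop}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Proposition \ref{prop:confine}, it suffices to work in a fixed strip $|\Im\lambda|\leq\gamma'$ with $\gamma'>\gamma$. Set $D_{m\ell}(\lambda)=D(\lambda,m,K_{m\ell}(\lambda))$. By Propositions \ref{prop:confine} and \ref{prop:angular}, apart from finitely many QNFs, one must find the zeros of $D_{m\ell}$ for large $\ell$, with $\Re\lambda$ within $o(\ell)$ of $[\lambda_-,\lambda_+]$. Each distinct zero of each $D_{m\ell}$ contributes one to the multiplicity. Note that $h\asymp1/\ell$.

Below, $I(\lambda)$ is evaluated at $L=\ell+\frac12$. Replacing $K^\sharp$ by $K_{m\ell}$ changes $L$ by $\mathcal O(h)$. By Lemma \ref{lem:actions}, this changes $I$ and $S$ by $\mathcal O(h\log(1/h))$. Thus for $|\lambda-\lambda_+|$ large, \eqref{eq:rho} and Cauchy's estimates give
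\begin{equation}\label{eq:tildeI}
\rho=e^{2\pi iE_\nu-2i\tilde I},\qquad\tilde I=I+\mathcal O(\eta),\qquad\tilde I'=\dot I+\mathcal O(\eta),
\end{equation}
where $\eta=h^{1/7}+|\lambda-\lambda_+|^{-1}$. The zeros are the solutions of $\tilde I=\pi(n+E_\nu)$ with $n\in\mathbb Z$. Let $C_1$ be a large constant.

\emph{Step 1: $\Re\lambda\leq\lambda_+-C_1$.} By Lemma \ref{lem:actions}, $\dot I(\lambda)=(1+o(1))\dot I(\Re\lambda)$ and $\dot I(\Re\lambda)\geq c$. Hence $|\Im I|\geq c|\Im\lambda|$. A solution of $\tilde I=\pi(n+E_\nu)$ therefore lies within $\mathcal O(\eta)$ of $\lambda^\sharp_{m\ell n}$.

Negative $n$ cannot occur. Indeed, bounded values of $I$ arise only near glancing points, where $I=\pi E+o(1)$, and there are no zeros with $\Re E\leq E_\nu-c_\nu$.

Conversely, $\Re\tilde I'\geq c$, so $\tilde I$ is injective on a disk of fixed radius about $\lambda^\sharp_{m\ell n}$. By Rouch\'e's theorem it takes the value $\pi(n+E_\nu)$ there. Since $S\asymp\lambda_+-\lambda^\sharp_{m\ell n}$, this proves part (1).

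\emph{Step 2: the widths.} Let $\lambda=\lambda_{m\ell n}$ and $S\to\infty$. Since $\log|\rho|=2\Im\tilde I$, the mean value theorem gives
\[
0=\log|\rho(\lambda)|=\log|\rho(\Re\lambda)|+(1+o(1))\,T\Im\lambda.
\]
Now apply \eqref{eq:modulus} at $\Re\lambda$, where $G=G_n+o(1)$. By Lemma \ref{lem:actions}, the values of $S$ at $\Re\lambda$ and at $\lambda^\sharp_{m\ell n}$ differ by $\mathcal O(\eta)$ away from glancing points. Near glancing points they differ by $\mathcal O(h^{1/7}\log(1/h))$, because $x_1\geq ch^{1/2}$. Both errors tend to zero, which proves \eqref{eq:width}.

\emph{Step 3: the sign near the top.} Suppose that $\lambda-\lambda_+=o(\ell)$. By Lemma \ref{lem:arc} and Cauchy's estimate for $K_{m\ell}-K^\sharp$,
\begin{equation}\label{eq:imq}
\Im q(x)\asymp h^{-1}\Im\lambda\quad\text{uniformly for }x\in[0,\infty].
\end{equation}
If $D_{m\ell}(\lambda)=0$ and $\Im\lambda>0$, then $\varphi$ decays exponentially. Multiplying \eqref{eq:radial} by $\bar\varphi$ and integrating gives $\int\Im q\,|\varphi|^2dx=0$. This is impossible, so there are no such zeros.

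\emph{Step 4: $|\Re\lambda-\lambda_+|\leq C_1$.} On $[0,x']$ one has $\Re q\asymp h^{-2}|x-x_c|^2$. By \eqref{eq:imq}, $\Im\int_0^{x'}q^{1/2}dx\asymp\Im\lambda\,\log(1/h)$. So on any fixed disk about $\lambda_+$, Proposition \ref{prop:radial} gives
\[
|\rho|\leq Ch^{-C|\Im\lambda|},\qquad\text{and}\qquad|\rho|\leq Ch^{c|\Im\lambda|}\ \text{ if }\Im\lambda\leq0.
\]
On the real axis $S$ is bounded, so $|\rho|\geq1+c$ by \eqref{eq:modulus}. Jensen's formula for $\rho-1$, centered at $\lambda_+$, shows that there are $\mathcal O(\log\ell)$ zeros.

The second upper bound gives $-\Im\lambda\leq C/\log\ell$ at each zero. The first gives $|\rho'|\leq C\log\ell$ within $1/\log\ell$ of the real axis. Hence $-\Im\lambda\geq c/\log\ell$.

\emph{Step 5: $\xi=\Re\lambda-\lambda_+\geq C_1$.} By Lemma \ref{lem:actions} and \eqref{eq:tildeI},
\[
2\mu\Im\tilde I=\pi\xi\big(1+\mathcal O((h\xi)^{1/2})\big)+\Im\lambda\Big(\log\frac1{h\xi}+\mathcal O(1)\Big)+\mathcal O(\eta).
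\]
Zeros lie on the set $\{\Im\tilde I=0\}$. On this set $\xi=\mathcal O(\log\ell)$, $-\Im\lambda\geq c/\log\ell$, and
\[
-\Im\lambda=\frac{\pi\xi}{\log\ell}+\mathcal O\Big(\frac{\log\log\ell}{\log\ell}\Big).
\]
This completes the proof of part (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:weyl}]
In the range $C_1\leq\xi\leq C\log\ell$ of Step 5,
\[
\tilde I'=\frac{\log\ell}{2\mu}+\mathcal O(\log\log\ell).
\]
Thus $\{\Im\tilde I=0\}$ is a graph over $\xi$, along which $\tilde I$ increases at this rate. There is one zero each time $\tilde I$ increases by $\pi$. The graph leaves $\{\Im\lambda\geq-\gamma\}$ at $\xi=\gamma\pi^{-1}\log\ell+\mathcal O(\log\log\ell)$. Including Step 4, the number of zeros of $D_{m\ell}$ with $\Re\lambda\geq\lambda_+-C_1$ and $\Im\lambda\geq-\gamma$ is therefore
\begin{equation}\label{eq:topcount}
\frac{\gamma(\log\ell)^2}{2\pi^2\mu}+\mathcal O(\log\ell\,\log\log\ell).
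\end{equation}
By Step 1, the number with $\Re\lambda\leq\min(R,\lambda_+-C_1)$ is $\pi^{-1}I(\min(R,\lambda_+))+\mathcal O(\log R)$.

Only $\mathcal O(R^2)$ pairs $(m,\ell)$ contribute. The functions $\lambda_+$ and $\mu$ of $(m,L)$ are smooth, positive, and homogeneous of degrees one and zero. The $\mathcal O(R\log R)$ pairs with $|\lambda_+-R|\leq C\log R$ cause a total error $\mathcal O(R(\log R)^3)$.

By Lemma \ref{lem:actions}, $I(\min(R,\lambda_+))$ varies by $\mathcal O(\log R)$ on unit squares in $(m,L)$. So its sum over $(m,\ell+\frac12)$ differs from its integral by $\mathcal O(R^2\log R)$. By homogeneity the integral is $\pi c_0R^3$. Summing \eqref{eq:topcount} over $\lambda_+\leq R$ gives the second term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:unstable}]
By Theorem \ref{theo:main}, apart from finitely many exceptions, the growing modes with $\Re\lambda\geq0$ are exactly the $\lambda_{m\ell n}$ with $\Re\lambda_{m\ell n}<m\Omega$. The closed set $\Tr\cap\{k\leq0\}$ is disjoint from the top, so $\nabla I$ is bounded on it. Each pair $(m,\ell)$ thus contributes $\pi^{-1}I(\min(R,m\Omega))+\mathcal O(1)$ modes, and summation gives $c_+R^3+\mathcal O(R^2)$.

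The constant $c_+$ is positive exactly when $(L-am)/\Xi<m\Omega$ for some $L\geq|m|$. This means $1/(1+|a|)<|\Omega|$, which is equivalent to $r_+^2<|a|$. If instead $|a|\leq r_+^2$, then $\lambda_-\geq m\Omega$. Since $I\geq\pi E_\nu$ in \eqref{eq:BS}, one has $\Re\lambda_{m\ell n}\geq\lambda_-+c$ for large $\ell$, and these modes decay.
\end{proof}

\section{Complex WKB analysis}\label{sect:wkb}

Turning points are avoided by going around them in the complex plane, as in the classical method of Zwaan and Dunham \cite{Du}. Both quantization conditions will be expressed by comparing the values of a solution at two conjugate points on the imaginary axis.

\subsection{Progressive paths}

Consider $u''+(q-V)u=0$ along a path $\Gamma$ on which $q\neq0$, and let $\Phi$ be a primitive of $q^{1/2}$. The path is \emph{progressive} if $\Im\Phi$ is monotone along it. A smooth path $x(s)$ is progressive if $q\,(dx/ds)^2\notin[0,\infty)$. Put
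\[
\mathcal V=\sup_\Gamma\frac{|q'|}{|q|^{3/2}}+\int_\Gamma\Big(\frac{|q''|}{|q|^{3/2}}+\frac{|q'|^2}{|q|^{5/2}}+\frac{|V|}{|q|^{1/2}}\Big)|dx|.
\]
The Liouville--Green theorem \cite[Chapter 6, Theorem 11.1]{Ol} states that if $\Gamma$ is progressive and $\mathcal V$ is small, there are solutions with
\[
u_\pm=q^{-1/4}e^{\pm i\Phi}(1+\mathcal O(\mathcal V)),\qquad u_\pm'=\pm iq^{1/2}u_\pm(1+\mathcal O(\mathcal V))
\]
along $\Gamma$. The path may be infinite. In that case the error in the solution which decays at the infinite end tends to zero there.

Choose the sign of $q^{1/2}$ so that $|e^{i\Phi}|$ increases along $\Gamma$, by a total factor $e^N$. Let $u$ be any solution, and let $\zeta=u'/(iq^{1/2}u)$ at the initial point $x_i$. Suppose that $\zeta$ stays away from $-1$ and $N$ is large. Expanding $u$ in terms of $u_\pm$ shows that at the final point $x_f$,
\begin{equation}\label{eq:dominant}
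u(x_f)=\frac{1+\zeta}2\,u(x_i)\Big(\frac{q(x_i)}{q(x_f)}\Big)^{1/4}e^{i(\Phi(x_f)-\Phi(x_i))}\big(1+\mathcal O(\mathcal V+e^{-2N})\big).
\end{equation}
Also $u'/u=iq^{1/2}$ at $x_f$, with the same relative error.

A compact path, independent of $h$, on which $q_0\,(dx/ds)^2\notin[0,\infty)$ will be called a \emph{fixed path}. It stays progressive for all complex $\hat p$ near $p_0$, with $\mathcal V=\mathcal O(h)$ and $N\asymp1/h$. When $k_0\neq0$, a fixed path may also end in a ray of small nonzero slope going to $\Re x=+\infty$, because $q-k^2$ and $V$ decay exponentially.

Fixed paths can be built from escape functions, as in \cite{HeSj}. If $\chi$ is real and $x(s)=s+i\delta\chi(s)$, then
\begin{equation}\label{eq:escape}
q_0(x)\,(dx/ds)^2=q_0(s)+i\delta\,(\chi q_0'+2\chi'q_0)(s)+\mathcal O(\delta^2).
\end{equation}
On an infinite interval $\chi$ is taken to be linear for large $s$, and then the error is uniform. So for small $\delta>0$ this is a fixed path, provided $\chi q_0'+2\chi'q_0\neq0$ on $\{q_0\geq0\}$. Where $q_0>0$, the condition says that $(\chi q_0^{1/2})'\neq0$. At a simple zero of $q_0$, it says that $\chi\neq0$.

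The following elementary fact is used repeatedly. Suppose that $(\omega u')'=Uu$ on a real interval, with $\omega>0$ and $\Re U>0$. Then
\begin{equation}\label{eq:convex}
\big(\Re(\omega u'\bar u)\big)'=\omega|u'|^2+\Re U\,|u|^2.
\end{equation}
If $u\not\equiv0$ and $\omega u'\bar u\to0$ at the left endpoint, it follows that $|u|$ is increasing and $\Re(u'/u)>0$.

\subsection{The angular equation}

\begin{proof}[Proof of Proposition \ref{prop:angular}]
For $a=0$ the eigenvalues are $\ell(\ell+1)$, and $L=K^{1/2}$. Assume $a\neq0$. The zeros of $F_0$ are $\pm z_0$ and $\pm iy_0$, where $0\leq z_0\leq1$ and $0<y_0\leq\infty$. In the first quadrant, let $\Psi$ be a primitive of $-\Xi F^{1/2}/w$, and let $H=\Re\Psi_0$ with $H(0)=0$. The harmonic function $H$ has no critical points in the open quadrant. On the boundary it behaves as follows:
\begin{itemize}
\item it vanishes on $[0,z_0]$ and is negative on $(z_0,1)$;
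\item it increases on $(1,1/|a|)$ from $0$ or $-\infty$ to $+\infty$;
\item it decreases on $(1/|a|,\infty)$ to a finite limit $H_\infty$;
\item it increases from $0$ to $H_\infty$ along $[0,iy_0)$, and is constant on the rest of the imaginary axis.
\end{itemize}
So the value $H_\infty/2$ is taken at exactly two boundary points, and a level curve joins them. Since $\Psi_0$ is conformal near this curve, it can be tilted so that $H$ strictly increases along it. This gives a fixed path from some $z_1\in(1,1/|a|)$ to some $iy_1$ with $0<y_1<y_0$. Here the Liouville--Green theorem is applied to $w^{1/2}\psi$, with $q=-\Xi^2F/w^2$.

Let $\psi=(z^2-1)^{|m|/2}s(z)$ be the solution with $s$ holomorphic at $z=1$ and $s(1)=1$. On $(1,z_1]$,
\[
(|w|\psi')'=\big(\Xi^2F/|w|+\mathcal O(1)\big)\psi,\qquad F=m^2+(z^2-1)\big(B+a^2A(z^2+1)\big).
\]
Thus $\Re(\psi'/\psi)>0$ at $z_1$, by \eqref{eq:convex}. Apply \eqref{eq:dominant} along the path and along its complex conjugate. At $\pm iy_1$ this gives $\psi=cF^{-1/4}e^\Psi(1+\mathcal O(h))$, with the same $c\neq0$. The two paths together form half of a contour for \eqref{eq:contour}, so $\Psi(iy_1)-\Psi(-iy_1)=i\pi L$. Taking into account the arguments of $F^{-1/4}$ and $(z^2-1)^{|m|/2}$,
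\[
\frac{s(iy_1)}{s(-iy_1)}=e^{i\pi(\tilde L-|m|-1/2)},\qquad\tilde L=L+\mathcal O(h).
\]
The function $\tilde L$ is holomorphic in $(\lambda,K)$ for $\hat p$ in a fixed neighborhood of $p_0$. Since $\partial_KL\asymp h$, the equation $\tilde L=\ell+\frac12$ has a unique solution $K_{m\ell}(\lambda)=K^\sharp(\lambda)+\mathcal O(1)$.

If $\Xi^2K$ is an eigenvalue, then $s$ is even or odd, so $\tilde L=\ell+\frac12$ for an integer $\ell$. Pairing \eqref{eq:angular} with $\psi$ shows that
\begin{equation}\label{eq:range}
\Im K=\mathcal O(|\lambda|+|m|),\qquad(\Re\lambda,m,\Re K+C)\text{ is admissible}.
\end{equation}
Near $\Tr$, admissibility implies $L\geq|m|$. Hence $\Re L\geq|m|-\mathcal O(h)$, and so $\ell\geq|m|$.

Conversely, let $K=K_{m\ell}(\lambda)$ with $\ell\geq|m|$. Then $\Re Q\geq c/h$, so $\Re(-F)\geq c/h$ on $[0,iy_1]$. By \eqref{eq:convex} on this segment, neither the even nor the odd solution of \eqref{eq:angular} vanishes at $iy_1$. Since $s(iy_1)=\pm s(-iy_1)$, one of the two parity components of $s$ vanishes identically. Therefore $s$ is also regular at $z=-1$, and $\Xi^2K$ is an eigenvalue.

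For real $\lambda$ the operator is self-adjoint, so these eigenvalues are real and algebraically simple. As $\Im\lambda$ varies they remain isolated, so the Riesz projections keep rank one.
\end{proof}

\subsection{The radial equation near the event horizon}

\begin{lem}\label{lem:horizon}
Let $p$ be almost real, with $p_0$ of type (1) or (3) in Lemma \ref{lem:cases}. Fix $x_b\in(0,\infty)$ with $q_0(x_b)<0$. Then $f(x_b)\neq0$, and $f'/f=-(-q)^{1/2}(1+\mathcal O(h))$ at $x_b$. For real $p$,
\begin{equation}\label{eq:amplitude}
|f(x_b)|^2=(1+o(1))\frac{|k|}{1-e^{-2\pi|k|/\varkappa}}\,|q(x_b)|^{-1/2}\exp\Big(2\int_{x_b}^{x_2}|q|^{1/2}dx\Big),
\end{equation}
where the fraction means $\varkappa/2\pi$ at $k=0$.
\end{lem}

\begin{proof}
Compact real intervals on which $q_0<0$ are fixed paths. By \eqref{eq:dominant}, it suffices to prove the lemma at any one point of the barrier to the right of $x_b$, with $o(1)$ or a small constant in place of $\mathcal O(h)$. By complex conjugation, assume $\Re k\geq0$. There are three cases.

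\emph{Case 1: $k_0>0$.} In \eqref{eq:escape} take $\chi=0$ near $x_b$, $\chi=1$ near $x_2$, and $\chi q_0^{1/2}$ increasing beyond $x_2$. This is a fixed path. The solution $f\sim e^{ikx}$ decays at its infinite end, so along it
\begin{equation}\label{eq:fLG}
f=k^{1/2}q^{-1/4}\exp\Big(ikx-i\int_x^\infty(q^{1/2}-k)\,dx\Big)(1+\mathcal O(\mathcal V)).
\end{equation}
For real $p$, deform the integral to the real axis to obtain \eqref{eq:amplitude}.

In the remaining cases $k_0=0$. Then $h^2b_1$ has a positive limit and $|b_j|\leq C^jh^{-2}$. Take $x_b$ large, so that $q-k^2$ equals $-b_1\sigma$ up to a small relative error on $\Re x\geq x_b$.

\emph{Case 2: $k_0=0$ and $\Re k\to\infty$.} Leave $x_b$ at angle $\pi/8$ and continue until $\Im x=\pi/(4\varkappa)$. Then move horizontally until $|b_1\sigma|=|k|^2/10$. Then go to infinity at angle $\pi/4$. On the three pieces, $q$ is close to $-b_1\sigma$, to $k^2+i|b_1\sigma|$, and to $k^2$, respectively. So the continuous argument of $q\,(dx/ds)^2$ stays in a compact subset of $(0,2\pi)$, and the path is progressive. Moreover $|q|\asymp|k|^2+|b_1\sigma|$ and $|q'|+|q''|=\mathcal O(|b_1\sigma|)$, which gives $\mathcal V=\mathcal O(1/|k|)$. Hence \eqref{eq:fLG} holds, and the conclusion follows as before.

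\emph{Case 3: $k$ converges.} In \eqref{eq:frob}, the numbers $f_j/b_1^j$ are bounded by $C^j$. They converge to the values obtained by setting $b_2=b_3=\dots=0$. At exceptional values of $k$ the same is true after division by $\Gamma(1-ik/\varkappa)$, by the maximum principle in $k$. In the variable $X=b_1^{1/2}e^{-\varkappa x}/\varkappa$, this means that
\[
\Big(\frac{b_1^{1/2}}{2\varkappa}\Big)^{-ik/\varkappa}\frac{f}{\Gamma(1-ik/\varkappa)}\longrightarrow\mathrm I_{-ik/\varkappa}(X),
\]
where $\mathrm I$ is the modified Bessel function. The convergence holds first for small $X$. By continuous dependence for the differential equation, it then holds in $C^1$ on compact subsets of $X>0$.

The limit is asymptotic to $(2\pi X)^{-1/2}e^X$. Apply \eqref{eq:dominant} along the real axis, from a large fixed value of $|X|$ to $x_b$, where $\mathcal V=\mathcal O(1/|X|)$. This proves the claim about $f'/f$. For real $p$, letting first $h\to0$ and then $X\to\infty$,
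\[
|q|^{1/2}\sim\varkappa X,\qquad\int_x^{x_2}|q|^{1/2}dx=X-\frac{\pi|k|}{2\varkappa}+o(1).
\]
Since $|\Gamma(1-ik/\varkappa)|^2=(\pi k/\varkappa)/\sinh(\pi k/\varkappa)$, this gives \eqref{eq:amplitude}.
\end{proof}

\subsection{The radial equation near infinity}

\begin{lem}\label{lem:nozeros}
Let $p$ be almost real. Suppose that $p_0$ is of type (1), or that $p_0\in\Tr$ is glancing and $\Re E\leq E_\nu-c_\nu$. Then $D(p)\neq0$ for small $h$.
\end{lem}

\begin{proof}
Let $\omega=x^{1/2+\nu}e^{-bx^2/2}$ and $\varphi=\omega v$, with $b\geq0$ to be chosen. By \eqref{eq:nearzero},
\[
(\omega^2v')'=\omega^2\big(-q-b^2x^2+4E_\nu b+\mathcal O(1)\big)v.
\]
In the first case take $b=0$ and $x_b$ small. In the second take $b=(1-\varepsilon)(\Re\beta)^{1/2}$ with $0<\varepsilon<c_\nu/E_\nu$. Then choose $x_b$ so small that $\Re(-q)\geq-\Re A+(1-\varepsilon)\Re\beta\,x^2$ on $[0,x_b]$.

In both cases the bracket has positive real part on $[0,x_b]$. By \eqref{eq:convex}, $\Re(\varphi'/\varphi)\geq-bx_b-C$ at $x_b$. On the other hand, Lemma \ref{lem:horizon} gives $\Re(f'/f)\leq-bx_b-c/h$ there. So $\varphi$ and $f$ are independent.
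\end{proof}

From now on, $\Phi(x)=\int_0^xq^{1/2}dx$ with $\Re q^{1/2}>0$ near $x=0$. Solutions are continued from the positive real axis to $\pm i\delta$ through $\Re x>0$. Let $y_\pm$ be the solutions with $y_\pm(\pm i\delta)=0$ and $y'_\pm(\pm i\delta)=1$, and put $Y=[y_+,y_-]=y_+(-i\delta)$. Any two solutions satisfy
\begin{equation}\label{eq:twopoint}
[u,v]\,Y=u(i\delta)v(-i\delta)-u(-i\delta)v(i\delta).
\end{equation}

\begin{lem}\label{lem:infinity}
Let $p$ be almost real. Suppose that $A_0>0$, or that $p_0\in\Tr$ is glancing and $\Re E\geq E_\nu-2c_\nu$. For small fixed $\delta>0$ one has $\varphi(\pm i\delta)\neq0$, $\Re(i\varphi'/\varphi)(i\delta)\geq-C$, and
\begin{gather}
\frac{\varphi(i\delta)}{\varphi(-i\delta)}=e^{i\pi(\nu+1/2)}\Big(\frac{q(-i\delta)}{q(i\delta)}\Big)^{1/4}e^{-i\Phi(i\delta)-i\Phi(-i\delta)}\big(1+\mathcal O(h^{1/7})\big),\label{eq:phiratio}\\
2iY=\big(q(i\delta)q(-i\delta)\big)^{-1/4}e^{i\Phi(-i\delta)-i\Phi(i\delta)}\,(G+o(1)).\label{eq:Y}
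\end{gather}
\end{lem}

\begin{proof}
For $0<t\leq\delta$, write $q_\pm(t)=q(\pm it)$ and $\varphi(\pm it)=(\pm it)^{1/2+\nu}v_\pm(t)$. By \eqref{eq:nearzero},
\begin{gather*}
(t^{1+2\nu}v_\pm')'=t^{1+2\nu}(q_\pm+\mathcal O(1))v_\pm,\\
\Re q_\pm\geq c(h^{-1}+h^{-2}t^2),\qquad q_+-q_-=\mathcal O(h^{-2}t^3).
\end{gather*}
By \eqref{eq:convex}, $|v_\pm|$ increases and $\Re(v'_\pm/v_\pm)>0$. This proves the first two claims. Next,
\[
t^{1+2\nu}(v_+'v_--v_+v_-')=\int_0^ts^{1+2\nu}\,\mathcal O(1+h^{-2}s^3)\,v_+v_-\,ds.
\]
Since $|v_+v_-|$ increases, $v_+'/v_+-v_-'/v_-=\mathcal O(t+h^{-2}t^4)$.

Set $t_1=h^{3/7}$. On $[t_1,\delta]$ both imaginary half-axes are progressive, with $\mathcal V=\mathcal O(h/t_1^2)=\mathcal O(h^{1/7})$. At $t_1$, the numbers $\zeta_\pm$ in \eqref{eq:dominant} lie within $o(1)$ of the sector $|\arg\zeta|\leq3\pi/4$, so \eqref{eq:dominant} applies. The estimates above show that, at $t_1$,
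\[
\frac{v_+}{v_-}=1+\mathcal O(h^{-2}t_1^5),\qquad\frac{q_+}{q_-}=1+\mathcal O(t_1),\qquad\frac{1+\zeta_+}{1+\zeta_-}=1+\mathcal O(t_1^3/h),
\]
and that $\int_0^{t_1}(q_+^{1/2}-q_-^{1/2})\,dt=\mathcal O(t_1^3/h)$. All of these errors are $\mathcal O(h^{1/7})$, which proves \eqref{eq:phiratio}.

If $A_0>0$, then \eqref{eq:Y} follows from \eqref{eq:dominant} on the polygonal path through $i\delta,\delta,-i\delta$. If $A_0=0$ and $\Re E\to\infty$, use the polygonal path through $i\delta,id,d,-id,-i\delta$, where $d=|A/\beta|^{1/2}/10$. Since $\arg A\to0$, it is progressive, and $\mathcal V=\mathcal O(1/|E|)$.

Finally, suppose that $E$ converges. In the variable $y=\beta^{1/4}x$, equation \eqref{eq:radial} converges, locally uniformly away from $y=0$, to
\[
u''+\big(4E-y^2-(\nu^2-\tfrac14)y^{-2}\big)u=0.
\]
Apply \eqref{eq:dominant} to $y_\pm$ along the imaginary axis, from $\pm i\delta$ to a large fixed value of $|y|$. There $\mathcal V=\mathcal O(|y|^{-2})$. It follows that $\pm2i\beta^{1/8}q(\pm i\delta)^{1/4}e^{\pm i\Phi(\pm i\delta)}y_\pm$ converges to the solution $u_\pm$ of the limit equation for which, as $t\to\infty$,
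\[
u_\pm(\pm it)\sim(4E+t^2)^{-1/4}\exp\Big(-\int_0^t(4E+s^2)^{1/2}ds\Big)\sim(E/e)^E\,t^{-1/2-2E}e^{-t^2/2}.
\]
In terms of Whittaker functions,
\[
u_\pm=(E/e)^E(e^{\mp i\pi/2}y)^{-1/2}\,W_{-E,\nu/2}(e^{\mp i\pi}y^2).
\]
Expressing $W$ through $M_{E,\pm\nu/2}$ \cite[Chapter 7]{Ol} shows that the Wronskian in $\xi$ of $W_{-E,\nu/2}(e^{-i\pi}\xi)$ and $W_{-E,\nu/2}(e^{i\pi}\xi)$ is
\[
\frac{-2\pi i}{\Gamma(E+E_\nu)\Gamma(E+1-E_\nu)}.
\]
Therefore $[u_+,u_-]=-2iG(E)$, which is \eqref{eq:Y}.
\end{proof}

\subsection{Connecting the two ends}

\begin{proof}[Proof of Proposition \ref{prop:radial}]
The first assertion is Lemma \ref{lem:nozeros}. In the remaining range, define
\[
\rho=\frac{\varphi(i\delta)\,f(-i\delta)}{\varphi(-i\delta)\,f(i\delta)}.
\]
It is shown below that $f(i\delta)\neq0$. By \eqref{eq:Y}, $Y\neq0$. So \eqref{eq:twopoint} shows that $D=0$ if and only if $\rho=1$.

\emph{Away from the top.} If $A_0>0$, fix $x_b$ inside the barrier. In \eqref{eq:escape} take $\chi(0)=1$, $\chi q_0^{1/2}$ decreasing on $[0,x_1)$, $\chi$ constant and positive near $x_1$, and $\chi=0$ near $x_b$. This is a fixed path from $x_b$ to $i\delta$.

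If $A_0=0$, take $x_b=\delta$ and use the segment from $\delta$ to $i\delta$. This is a fixed path, because $q_0=-\beta_0x^2(1+\mathcal O(\delta))$ and $\Re x^2$ decreases linearly along the segment.

By Lemma \ref{lem:horizon}, \eqref{eq:dominant} applies to $f$ on this path and on its conjugate. In the barrier, $f$ is approximated by $c(-q)^{-1/4}\exp(-\int_{x_1}^x(-q)^{1/2}dx)$. Continuing this expression above and below $x_1$ gives
\begin{equation}\label{eq:fends}
f(\pm i\delta)=c\,e^{\mp i\pi/4}q(\pm i\delta)^{-1/4}e^{\mp i(\Phi(\pm i\delta)-I)}(1+\mathcal O(h)).
\end{equation}
Together with \eqref{eq:phiratio}, this proves \eqref{eq:rho}.

\emph{At the top.} Let $x_0$ be the double zero of $q_0$, and recall that $k_0>0$. Two paths $\Gamma_\pm$ of the form \eqref{eq:escape} will join infinity to $\pm i\delta$.

For $\Gamma_+$, take $\chi>0$ with $\chi(0)=1$. Let $\chi$ be constant near $x_0$, and let $(\chi q_0^{1/2})'$ have the sign of $s-x_0$. Near $x_0$, the imaginary part of $q_0(s+i\delta\chi)$ can vanish only when $s-x_0=\mathcal O(\delta^2)$. There its real part is negative. So $\Gamma_+$ is a fixed path, and \eqref{eq:fLG} holds along it with error $\mathcal O(h)$.

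For $\Gamma_-$, take $\chi(0)=-1$. Let $\chi$ be a positive multiple of $s-x_0$ near $x_0$, and let $(\chi q_0^{1/2})'>0$ for $s\neq x_0$. Near $x_0$ the error in \eqref{eq:escape} is $\mathcal O(\delta^2(s-x_0)^2)$. So $\Gamma_-$ is a fixed path outside any neighborhood of $x_0$. Translate its middle part by $x_c-x_0=o(1)$, and write that part as $x=x_c+e^{i\vartheta}s$, with $\vartheta>0$ small. Then
\[
q\,(dx/ds)^2=e^{2i\vartheta}\Big(\alpha+\tfrac12q''(x_c)e^{2i\vartheta}s^2(1+\mathcal O(s))\Big).
\]
Since $h\Im\alpha$ is bounded, $\arg\alpha$ is close to $0$ or $\pi$ when $h|\alpha|$ is large. For small $s$, the argument of the right side then stays in a compact subset of $(0,2\pi)$, and $|q|\asymp|\alpha|+h^{-2}s^2$. Thus $\Gamma_-$ is progressive, with $\mathcal V=\mathcal O(h+1/(h|\alpha|))$, and \eqref{eq:fLG} holds along it as well.

The paths $\Gamma_\pm$ enclose the single turning point $x_1$, whether $\Re\alpha$ is negative or positive. So \eqref{eq:fends} holds with this larger error. This completes the proof of (1).

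Suppose now that $h\alpha$ is bounded. Outside the disk $|x-x_c|\leq C'h^{1/2}$, the path $\Gamma_-$ is still progressive, with $\mathcal V$ small. Inside the disk, the equation has bounded coefficients in the variable $h^{-1/2}(x-x_c)$. Also $\int q^{1/2}dx=\mathcal O(1)$ along arcs of its boundary. Deforming the phase integral on $\Gamma_+$ to pass along this boundary, one obtains
\[
\Big|\frac{f(-i\delta)}{f(i\delta)}\Big|\leq C\,\big|e^{i\Phi(i\delta)+i\Phi(-i\delta)-2i\Phi(x')}\big|.
\]
With \eqref{eq:phiratio}, this proves (3).

\emph{Real parameters.} If $p$ is real, then $|\varphi(i\delta)|=|\varphi(-i\delta)|$. The function $f^*(x)=\overline{f(\bar x)}$ is also a solution, and $[f,f^*]=-2ik$. Put $P=\Im\Phi(i\delta)$. By \eqref{eq:twopoint} and \eqref{eq:Y},
\[
|f(-i\delta)|^2-|f(i\delta)|^2=2ikY=k\,|q(i\delta)|^{-1/2}e^{2P}(G+o(1)).
\]
On the other hand, \eqref{eq:amplitude} and \eqref{eq:fends} give
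\[
|f(i\delta)|^2=(1+o(1))\frac{|k|}{1-e^{-2\pi|k|/\varkappa}}\,|q(i\delta)|^{-1/2}e^{2P+2S}.
\]
At the top, the same formula follows from \eqref{eq:fLG} on $\Gamma_+$, for all $\alpha$. Dividing the two identities gives \eqref{eq:modulus}.
\end{proof}

\section{QNFs away from the trapped set}\label{sect:away}

It remains to bound the QNFs from above, and to exclude the limits of types (1) and (2).

\begin{proof}[Proof of Proposition \ref{prop:confine}]
The upper bound is a standard energy estimate. Use the twisted stress-energy tensor of \cite{HW}, in the form given in \cite[Sections 3.4 and 4]{G17}. Let $N$ be a stationary, future timelike vector field on $\{r\geq r_+\}$ which equals $\partial_t$ for large $r$. Consider a QNM $e^{-i\lambda t^\star}u$ with $|\lambda|$ large. Its $N$-energy $\mathcal E$ on $\{t^\star=0\}$ is comparable to $\|u\|_{\mathcal H^1}^2+|\lambda|^2\|u\|_{\mathcal L^2}^2$, in the norms of \cite[Section 2.2]{G17}.

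Apply the divergence theorem to the $N$-current. The flux through the conformal boundary vanishes by the boundary condition. The flux through the horizon is nonnegative up to a multiple of $\int_{r=r_+}|u|^2$, which is $\mathcal O(\mathcal E)$ by the trace theorem. The divergence is supported where $r$ is bounded, so its integral is also $\mathcal O(\mathcal E)$. Therefore $2\Im\lambda\,\mathcal E\leq C\mathcal E$, which bounds $\Im\lambda$.

Now take a sequence of modes as in the statement. The estimates \eqref{eq:range} use only the boundedness of $\Im\lambda$. So the sequence is almost real, and $p_0$ is admissible. Lemma \ref{lem:nozeros} shows that $p_0$ is not of type (1).

Suppose that $p_0$ is of type (2). By complex conjugation, assume $k_0>0$. In \eqref{eq:escape} take $\chi(0)=1$ and $(\chi q_0^{1/2})'>0$. This is a fixed path from infinity to $i\delta$, and along it $f$ is given by \eqref{eq:fLG}. Hence at $i\delta$,
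\[
\Re(if'/f)=-\Re q^{1/2}+\mathcal O(1)\leq-c/h.
\]
But $\Re(i\varphi'/\varphi)\geq-C$ there, by Lemma \ref{lem:infinity}. So $D\neq0$, a contradiction.

Thus $p_0$ is of type (3). Since $\Re\lambda\geq0$, it lies in $\Tr$.
\end{proof}

\end{document}
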